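\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathcal I}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Rep}{Rep}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spherical functions and positivity of $\beta$-addition for small $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spherical transform turns a sum of independent unitarily invariant random
matrices into a product. The transform exists for every Dyson index $\beta>0$,
and it is conjectured that a product of transforms of probability measures is
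always the transform of a probability measure. We prove this for every size $n$,
arbitrary spectra, and all $\beta$ below an explicit bound of order $4/n^2$.
For simple spectra the sum has the full Horn polytope as its support, and away
from finitely many hyperplanes its density is an explicit sum of positive terms.
The coefficients are Poincar\'e polynomials of varieties of stable quiver
representations, evaluated at $e^{\pi\ii\beta/2}$. For every $\beta>0$ we prove
the Horn inequalities, and positivity for well separated spectra.
\end{abstract}

\section{Introduction}

The eigenvalue distribution of a sum of independent invariant random matrices
can be found by harmonic analysis. Kuijlaars and Rom\'an
\cite[Theorem 1.1]{KR} did this for complex Hermitian matrices: the spherical
transform of the sum is the product of the transforms, and an inversion formula
returns the density. Spherical functions, transform and inversion formula exist
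for every $\beta>0$ as a part of Dunkl theory. The values $\beta=1,2,4$
correspond to real, complex and quaternion matrices. For other values there is
no matrix model, and the main question is whether the inverse transform of a
product is a probability distribution at all.

A positive answer is conjectured, see R\"osler \cite{Ros}, Gorin and Marcus
\cite[Conjecture 2.1]{GM}, and the recent survey \cite{RV26}. Besides
$\beta=1,2,4$, it is known for $n=2$ by Gegenbauer's product formula, and for
special summands, such as those of rank one and the Gaussian $\beta$-ensemble.
Recently Mergny \cite{Mer} proved positivity of the limiting convolution that
arises when $n\to\infty$ with $n\beta$ fixed. The goal of this paper is to prove
the conjecture for each finite $n$, for arbitrary summands, and for an interval
of values of $\beta$.

We first fix the notation. Throughout, $n\ge3$ and $\theta=\beta/2$. Let
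$W=\{x\in\mathbb R^n : x_1\ge\dots\ge x_n\}$, with the measure
\[ d\omega(x)=\Delta_n(x)^\beta\,dx,\qquad \Delta_n(x)=\prod_{j<k}(x_j-x_k). \]
The Dunkl operators are
\begin{equation}\label{eq:Dunkl}
 T_jf(x)=\partial_jf(x)+\theta\sum_{k\ne j}\frac{f(x)-f(r_{jk}x)}{x_j-x_k},
\end{equation}
where $r_{jk}$ interchanges two coordinates. The Dunkl kernel $E(x,y)$ is the
analytic solution of $T_jE(\cdot,y)=y_jE(\cdot,y)$ with $E(0,y)=1$, see
\cite{dJ,Opd}. The spherical functions and the spherical transform of a finite
measure $\rho$ on $W$ are
\[ \varphi_s(x)=\frac1{n!}\sum_{w\in S_n}E(wx,\ii s),\qquad
 \widehat\rho(s)=\int_W\varphi_s(-x)\,d\rho(x),\qquad s\in\mathbb R^n. \]
For $\beta=2$, $\varphi_s$ is the Harish-Chandra/Itzykson-Zuber integral used in
\cite{KR}. The transform is injective \cite[Theorem 2.6]{RV98}. We write
$\widehat f$ for the transform of $f\,d\omega$. For symmetric Schwartz functions
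one has \cite{dJ}
\begin{equation}\label{eq:inv}
 f(x)=\gamma^{-2}\int_W\widehat f(s)\varphi_s(x)\,d\omega(s),\qquad
 \gamma=\int_We^{-|x|^2/2}\,d\omega(x).
\end{equation}

For $a,b\in W$ the Horn polytope $H(a,b)\subset W$ is the set of spectra of
$A+B$, where $A$ and $B$ are Hermitian with spectra $a$ and $b$. We put
\[ g=\tfrac12(n-1)(n-2),\qquad h_n=\max(n,g+1). \]

\begin{theorem}\label{thm:main}
Suppose that $0<\beta<2/h_n$.
\begin{enumerate}
\item[\rm(a)] For all $a,b\in W$ there is a unique probability measure
$\rho_{a,b}$ on $W$ with
\begin{equation}\label{eq:product}
 \varphi_s(a)\varphi_s(b)=\int_W\varphi_s(c)\,d\rho_{a,b}(c),
 \qquad s\in\mathbb R^n.
\end{equation}
It is concentrated on $H(a,b)$.
\item[\rm(b)] If $\Delta_n(a)\Delta_n(b)\ne0$, then the support of $\rho_{a,b}$
equals $H(a,b)$. Away from finitely many hyperplanes, $\rho_{a,b}$ has the
density \eqref{eq:density} below, in which all terms are positive.
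\item[\rm(c)] For all probability measures $\rho_1,\rho_2$ on $W$ there is a
unique probability measure on $W$ with transform
$\widehat\rho_1\cdot\widehat\rho_2$. If this product is in $L^1(\omega)$, then
\begin{equation}\label{eq:sumdensity}
 f(x)=\gamma^{-2}\int_W\widehat\rho_1(s)\,\widehat\rho_2(s)\,
 \varphi_s(x)\,d\omega(s)
\end{equation}
is its density with respect to $\omega$. In particular $f\ge0$.
\end{enumerate}
\end{theorem}

Part (c) is the statement of \cite[Theorem 1.1]{KR} for the new values of
$\beta$. The range is $\beta<2/3$ for $n=3$ and $\beta<4/(n^2-3n+4)$ for
$n\ge4$. We do not prove the conjecture for all $\beta$.

Theorem \ref{thm:main} comes from a result on the monic Jack polynomials
$P_\lambda$ with parameter $\alpha=1/\theta$. Their structure constants,
\[ P_\lambda P_\mu=\sum_\nu c_{\lambda\mu}^\nu(\theta)P_\nu, \]
are rational in $\theta$, and $c_{\lambda\mu}^\nu(1)$ is the
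Littlewood-Richardson coefficient.

\begin{theorem}\label{thm:Jack}
Let $\lambda,\mu,\nu$ be partitions with at most $n$ parts. If
$c_{\lambda\mu}^\nu(1)>0$, then $c_{\lambda\mu}^\nu(\theta)>0$ for
$0<\theta<1/h_n$. If $c_{\lambda\mu}^\nu(1)=0$, then
$c_{\lambda\mu}^\nu(\theta)=0$ for all $\theta$.
\end{theorem}

What matters for Theorem \ref{thm:main} is that the bound on $\theta$ does not
depend on the sizes of the parts. The vanishing statement was conjectured by
Stanley \cite[Conjecture 8.4]{Sta}. Nonnegativity for all $\theta>0$ is
predicted by his Conjecture 8.3.

In Section 2 we write $c_{\lambda\mu}^\nu(\theta)$ as an integral over a torus
and deform the torus into real chambers, on which the integrand is positive.
The coefficient of a chamber is an alternating sum of phases. We identify it
with the Poincar\'e polynomial of a smooth projective variety, and the hard
Lefschetz theorem gives its sign. In Section 3 we take a scaling limit and prove
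Theorem \ref{thm:main}. Section 4 contains two results for every $\beta>0$.

\begin{remark}
For $c_{\lambda\mu}^\nu(1)=1$ a product formula
\cite[Conjecture 8.5]{Sta} has just been announced by Safonkin \cite{Saf}, who
also reports a Lean proof of it by Mickler \cite{Mic}. The title of \cite{Mic}
refers to Stanley's conjectures in the plural, and we have not been able to
consult it. A proof of Conjectures 8.3 and 8.4 would give Theorem
\ref{thm:Jack} for all $\theta>0$, and hence, by Section \ref{sec:limit}, parts
(a) and (c) of Theorem \ref{thm:main} for all $\beta$. The explicit formulas
\eqref{eq:formula} and \eqref{eq:density}, from which we obtain part (b), are
not part of those conjectures.
\end{remark}

\section{Jack polynomials}

In this section $0<\theta<1/n$ and $q=e^{\pi\ii\theta}$.

\subsection{An integral over a torus}

We use the following facts from \cite[VI.10]{Mac}. The Jack polynomials in $k$
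variables are orthogonal for
\[ \langle f_1,f_2\rangle_k=\int_{\mathbb T^k}f_1\overline{f_2}\,D_k\,dz,
 \qquad D_k(z)=\prod_{i\ne j}(1-z_i/z_j)^\theta, \]
where $dz$ is normalized Haar measure. They satisfy
$P_{\kappa+(1,\dots,1)}=z_1\cdots z_kP_\kappa$, which defines $P_\kappa$ for all
weakly decreasing integer vectors $\kappa$. By triangularity and orthogonality,
$\overline{P_\nu}=P_{\nu^*}$ on $\mathbb T^n$, where
$\nu^*=(-\nu_n,\dots,-\nu_1)$. Finally
$\prod_{i,j}(1-x_iy_j)^{-\theta}=\sum_\kappa P_\kappa(x)Q_\kappa(y)$, where
$Q_\kappa$ is a positive multiple of $P_\kappa$.

For a partition $\kappa$ with at most $k<n$ parts it follows that
\begin{equation}\label{eq:step}
 \langle P_\kappa,Q_\kappa\rangle_k\,P_\kappa(x_1,\dots,x_{k+1})
 =\int_{\mathbb T^k}P_\kappa(z)\prod_{i,j}(1-x_i/z_j)^{-\theta}D_k(z)\,dz
\end{equation}
when all $|x_i|<1$. Each $z_j$ occurs in at most $n$ singular factors, and
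$n\theta<1$. By H\"older's inequality the integral of the absolute value is
therefore bounded uniformly for $x\in\mathbb T^{k+1}$. Since
$|1-tz|\ge|1-z|/2$ for $|z|=1$ and $0\le t\le1$, dominated convergence extends
\eqref{eq:step} to such $x$. Iterating \eqref{eq:step} gives the integral
representation of \cite{AMOS},
\begin{multline}\label{eq:AMOS}
 P_\kappa(z^{(n)})=C_\kappa\prod_i(z_i^{(n)})^{\kappa_n}\\
 \times\int\prod_{k=1}^{n-1}\prod_j(z_j^{(k)})^{\kappa_k-\kappa_{k+1}}
 \prod_{i,j}\bigl(1-z_i^{(k+1)}/z_j^{(k)}\bigr)^{-\theta}
 D_k(z^{(k)})\,dz^{(k)},
\end{multline}
where $\kappa\in\mathbb Z^n\cap W$, $z^{(k)}\in\mathbb T^k$, and
\begin{equation}\label{eq:C}
 C_\kappa^{-1}=\prod_{k=1}^{n-1}
 \langle P_{\kappa[k]},Q_{\kappa[k]}\rangle_k>0,\qquad
 \kappa[k]=(\kappa_j-\kappa_{k+1})_{j=1}^k.
\end{equation}

We apply this to $\kappa^1=\lambda$, $\kappa^2=\mu$, $\kappa^3=\nu^*$, where we
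may assume $|\nu|=|\lambda|+|\mu|$. The variables are organized by a quiver. It
has nodes $(\ell,k)$ with $\ell=1,2,3$ and $1\le k\le n$, where the three nodes
$(\ell,n)$ are identified to one central node $o$. The arrows are
$(\ell,k)\to(\ell,k+1)$, and the dimension vector is $d_{(\ell,k)}=k$. Let $\II$
be an index set with $d_v$ elements over each node $v$, so that
$N=|\II|=n+3\binom n2$. For $i\ne j$ in $\II$ put
\[ m_{ij}=\begin{cases}
 1&\text{if there is an arrow from the node of $j$ to the node of $i$},\\
 -1&\text{if $i$ and $j$ lie over the same node},\\
 0&\text{otherwise}.\end{cases} \]

A \emph{weight} is a vector $\zeta\in\mathbb R^\II$ with sum zero that is
constant over each node. For $S\subset\II$ the number
$\zeta(S)=\sum_{i\in S}\zeta_i$ depends only on the dimension vector $e$ of $S$,
and we also write $\zeta(e)$. We define a weight $\sigma$ by
\begin{equation}\label{eq:sigma}
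 \sigma_{(\ell,k)}=\kappa^\ell_k-\kappa^\ell_{k+1}\quad(k<n),\qquad
 \sigma_o=\kappa^1_n+\kappa^2_n+\kappa^3_n.
\end{equation}
Then \eqref{eq:AMOS} and orthogonality give
\begin{equation}\label{eq:cV}
 c_{\lambda\mu}^\nu(\theta)=
 \frac{C_\lambda C_\mu C_{\nu^*}}{\langle P_\nu,P_\nu\rangle_n}\,V,
 \qquad V=\int_{\mathbb T^\II}F(z)\,dz,
\end{equation}
where, with principal branches,
\[ F(z)=\prod_iz_i^{\sigma_i}\prod_{i\ne j}(1-z_i/z_j)^{-\theta m_{ij}}. \]

The decay of $F$ away from the torus will follow from a special case of a lemma
of Kac \cite{Kac}. We write $m(S,T)=\sum_{i\in S,j\in T}m_{ij}$ and
$\osc x=\max_ix_i-\min_ix_i$.

\begin{lemma}\label{lem:Kac}
If $\emptyset\ne S\ne\II$, then $m(S,S^c)+m(S^c,S)\ge1$. Consequently
$\sum_{i\ne j}m_{ij}|x_i-x_j|\ge\osc x$ for $x\in\mathbb R^\II$.
\end{lemma}
\begin{proof}
Let $e$ be the dimension vector of $S$ and $f_v=e_v/d_v$. The dimensions of the
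neighbors of $v$ add up to $2d_v$ for $v\ne o$, and to $3(n-1)$ for $v=o$. Hence
\begin{align*}
 m(S,S^c)+m(S^c,S)
 &=\sum_{u\to v}d_ud_v(f_u+f_v-2f_uf_v)-2\sum_vd_v^2f_v(1-f_v)\\
 &=\sum_{u\to v}d_ud_v(f_u-f_v)^2+n(n-3)f_o(1-f_o).
\end{align*}
This nonnegative integer can vanish only if $f$ is constant. Since
$d_{(1,1)}=1$, the constant is then $0$ or $1$. For the second claim apply the
first to $S=\{i:x_i>t\}$ and integrate over $t$.
\end{proof}

\subsection{Deformation of a simplex}

The next lemma is a holomorphic version of the signed decomposition of a
polytope into cones, see Lawrence \cite{Law}. Let
$\Sigma=\{t\in\mathbb R^N:t_k\ge0,\ \sum t_k=L\}$, with vertices
$L\mathbf e_1,\dots,L\mathbf e_N$. We use Lebesgue measure in any $N-1$ of the
coordinates.

\begin{lemma}\label{lem:simplex}
Let $\eta_1,\dots,\eta_N$ be distinct real numbers. Let $\Phi$ be holomorphic
near the tube $\Re t\in\Sigma$ in the complex hyperplane $\sum t_k=L$. Suppose
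that $|\Phi(t)|\le Ce^{-\delta|\Im t|}$, with $\delta>0$, at all points of the
tube with $\eta\cdot\Im t\ge0$. Then
\[ \int_\Sigma\Phi(t)\,dt=\ii^{N-1}\sum_{j=1}^N
 \prod_{k\ne j}\sgn(\eta_k-\eta_j)\int_{K_j}\Phi(L\mathbf e_j+\ii u)\,du, \]
where $K_j=\{u\in\mathbb R^N:\sum u_k=0,\ (\eta_k-\eta_j)u_k>0
\text{ for }k\ne j\}$.
\end{lemma}
\begin{proof}
Put $v_k(t)=t_k(\eta_k-\eta\cdot t/L)$. Then $\sum v_k=0$ and
$\eta\cdot v=\sum t_k(\eta_k-\eta\cdot t/L)^2\ge0$, and $v$ vanishes only at the
vertices. The maps $t\mapsto t+\ii sv(t)$, $s\ge0$, send each facet $t_k=0$ into
the complex hyperplane $t_k=0$. The form $\Phi\,dt$ is closed and restricts to
zero on these hyperplanes. By Stokes' theorem
\[ \int_\Sigma\Phi\,dt=\int_\Sigma\Phi(t+\ii sv(t))\det(I+\ii s\,Dv(t))\,dt. \]
On the part of $\Sigma$ where $t_j$ is the largest coordinate we use the
coordinates $t'=(t_k)_{k\ne j}$. There $v_k=(\eta_k-\eta_j)t_k+O(|t'|^2)$ for
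$k\ne j$, and so $|v|\ge c|t'|$ for some $c>0$. Substitute $t'=y/s$. For $s\ge1$
the new integrand is $O(e^{-\delta c|y|})$, and as $s\to\infty$ it tends to
\[ \Phi(L\mathbf e_j+\ii u)\,\ii^{N-1}\prod_{k\ne j}(\eta_k-\eta_j),
 \qquad u_k=(\eta_k-\eta_j)y_k\quad(k\ne j). \]
The lemma follows by dominated convergence.
\end{proof}

\subsection{Deformation of the torus}

Define the weight $\tau$ by
$\tau_i=\sigma_i-\frac\theta2\sum_{j\ne i}(m_{ij}-m_{ji})$, so that
\begin{equation}\label{eq:tau}
 \tau(S)=\sigma(S)-\tfrac\theta2\bigl(m(S,S^c)-m(S^c,S)\bigr).
\end{equation}
We call a weight $\zeta$ \emph{generic} if it is rational and $\zeta(S)\ne0$
whenever $\emptyset\ne S\ne\II$. Generic weights are dense, because $d$ has an
entry $1$. We fix any generic $\zeta$ so close to $\tau$ that
\begin{equation}\label{eq:zeta}
 |(\zeta-\tau)\cdot x|\le\tfrac\theta4\osc x,\qquad x\in\mathbb R^\II.
\end{equation}

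For a total order $\prec$ on $\II$ let $m_\prec=\sum_{i\prec j}m_{ij}$. Let
$\mathcal C_\prec$ be the chamber of all $x\in\mathbb R^\II$, taken modulo common
translation, with $x_i>x_j$ whenever $i\prec j$. We integrate over it by setting
one central coordinate equal to zero, and we put
\[ I_\prec=\int_{\mathcal C_\prec}e^{\sigma\cdot x}
 \prod_{i\ne j}\bigl|1-e^{x_i-x_j}\bigr|^{-\theta m_{ij}}\,dx. \]
Let $w=(w_1,\dots,w_N)$ be a listing of $\II$ and $W_k=\{w_1,\dots,w_k\}$. A
position $k<N$ is a \emph{descent} if $w_{k+1}\prec w_k$. We say that $w$ is
\emph{compatible} with $\prec$ if the descents are exactly the $k$ with
$\zeta(W_k)>0$. Let $\operatorname{des}w$ be the number of descents, and let
$\operatorname{inv}w$ be the sum of $m_{ij}$ over all pairs $i\prec j$ such that
$i$ comes after $j$ in $w$. Define the Laurent polynomial
\begin{equation}\label{eq:A}
 A_\prec(r)=\sum_{w\text{ compatible}}(-1)^{\operatorname{des}w}\,
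 r^{-\operatorname{inv}w}.
\end{equation}

\begin{lemma}\label{lem:torus}
We have
\[ V=\Bigl(\frac{\ii}{2\pi}\Bigr)^{N-1}\sum_\prec
 q^{-m_\prec}A_\prec(q^{-2})\,I_\prec. \]
The sum is over the orders that have a compatible listing, and $I_\prec$ is
finite for these.
\end{lemma}
\begin{proof}
Let $x_i=\log|z_i|$ and $y_+=\max(y,0)$. By Lemma \ref{lem:Kac} and
\eqref{eq:zeta},
\[ \sigma\cdot x-\theta\sum_{i\ne j}m_{ij}(x_i-x_j)_+
 =\tau\cdot x-\frac\theta2\sum_{i\ne j}m_{ij}|x_i-x_j|
 \le\zeta\cdot x-\frac\theta4\osc x. \]
For $|z|=e^y$ we have $\frac12e^{y_+}\min(1,|y|)\le|1-z|\le2e^{y_+}$. Therefore
\begin{equation}\label{eq:bound}
 |F(z)|\le Ce^{-\frac\theta4\osc x}
 \prod_{m_{ij}=1}\bigl(1+|x_i-x_j|^{-\theta}\bigr)
 \qquad\text{if }\zeta\cdot x\le0.
\end{equation}
If the arguments of the $z_i$ stay a fixed distance apart, the product in
\eqref{eq:bound} can be replaced by a constant. The right-hand side of
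\eqref{eq:bound} is integrable modulo translation. Indeed,
$\osc x\ge N^{-1}\sum|x_i|$ when one coordinate is zero. We integrate from the
ends of the legs towards the center, and each variable meets at most $n$
singular factors when its turn comes, so H\"older's inequality applies.

The function $F$ is invariant under common scaling of the $z_i$. Up to a null
set, the torus modulo rotation is a disjoint union of simplices, one for each
cyclic order $(w_1,\dots,w_N)$ of $\II$. The coordinates are given by
$z_{w_{k+1}}/z_{w_k}=e^{\ii t_k}$, with indices modulo $N$, $t_k>0$ and
$\sum t_k=2\pi$. The measure is $(2\pi)^{1-N}dt$. The function $F$ is
holomorphic where all $\Re t_k>0$. With $u=\Im t$ we have
\[ u_k=x_{w_k}-x_{w_{k+1}},\qquad \zeta\cdot x=\sum_k\zeta(W_k)u_k. \]
The numbers $\eta_k=-\zeta(W_k)$ are distinct, since $\zeta$ is generic. We
apply Lemma \ref{lem:simplex} to the smaller simplex on which all
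$t_k\ge\varepsilon$.

A cyclic order together with a vertex is the same as a listing $w$, if we let
the long gap be $t_N$. Then $\eta_N=0$, so the corresponding cone is the union
of the chambers $\mathcal C_\prec$ with which $w$ is compatible, up to a null
set. Its sign is $(-1)^{\operatorname{des}w}$. On this cone $\zeta\cdot x\le0$,
and $F$ is evaluated at $z_{w_k}=\exp(x_{w_k}+\ii k\varepsilon)$.

Let $\varepsilon\to0$, which is allowed by \eqref{eq:bound}. If $j\prec i$, then
$1-z_i/z_j$ has a positive limit. If $i\prec j$, its argument tends to $-\pi$
when $i$ comes after $j$ in $w$, and to $\pi$ otherwise. Hence $F$ tends to the
integrand of $I_\prec$ times $q^{2\operatorname{inv}w-m_\prec}$. Summing over
$w$ and $\prec$ gives the lemma.
\end{proof}

\subsection{Stable representations}

Let $\Rep$ be the space of representations of the quiver with dimension vector
$d$, with bases indexed by $\II$. Its coordinates are the matrix entries $(i,j)$
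with $m_{ij}=1$. The group $G=\prod_v\mathrm{GL}(d_v)$ acts on it, and a direct
count gives
\begin{equation}\label{eq:dim}
 \dim\Rep-\dim G+1=g,\qquad \sum_{i\ne j}m_{ij}=N-1+g.
\end{equation}
A representation is \emph{$\zeta$-semistable} if $\zeta(U)\le0$ for all
subrepresentations $U$, where $\zeta(U)$ means $\zeta(\dim U)$. It is
\emph{$\zeta$-stable} if the inequality is strict for all proper nonzero $U$.
For generic $\zeta$ the two notions agree.

The representations that have a subrepresentation of dimension $e$ form a closed
set, the image of a projective morphism defined over $\mathbb Z$. Let
$\mathcal E$ be the set of those $e$ for which this is all of $\Rep$. We work in
a characteristic $p$ so large that $\mathcal E$ is the same over
$\overline{\mathbb F}_p$ as over $\mathbb C$. A general representation has only
subrepresentations with dimensions in $\mathcal E$. Thus $\zeta$-semistable
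representations exist if and only if $\zeta\le0$ on $\mathcal E$.

We use the following result of King \cite{King}, see also \cite{Rei}. The quiver
has no oriented cycles, $d$ is indivisible and $\zeta$ is generic. Therefore the
open set $\Rep^{st}$ of stable representations, if nonempty, is a principal
bundle for $G/\text{scalars}$ over a smooth projective variety $\mathcal M$ of
dimension $g$, which carries a universal representation.

Let $R_\prec\subset\Rep$ and $B_\prec\subset G$ be defined by the vanishing of
all entries $(i,j)$ with $j\prec i$. Then $B_\prec$ is a Borel subgroup that
preserves the linear space $R_\prec$. We put
\[ X_\prec=(R_\prec\cap\Rep^{st})/B_\prec. \]
This is a closed subvariety of the flag bundle $\Rep^{st}/B_\prec$ over
$\mathcal M$, and it is the base of a principal bundle with smooth total space.
So if it is nonempty, it is smooth and projective, of dimension
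$D_\prec=m_\prec-N+1$. It parametrizes stable representations with a complete
flag of subrepresentations, in the manner of Lusztig \cite{Lus}. With $l$-adic
cohomology over $\overline{\mathbb F}_p$, let
\[ p_\prec(q)=\sum_j\dim H^j(X_\prec)\,q^{D_\prec-j}. \]

The next count follows Reineke's method for $\mathcal M$ itself \cite{Rei}.

\begin{lemma}\label{lem:count}
For every power $r$ of $p$,
\[ \#X_\prec(\mathbb F_r)=r^{m_\prec}(r-1)^{1-N}A_\prec(r). \]
\end{lemma}
\begin{proof}
For $M\in R_\prec(\mathbb F_r)$ consider the poset of subrepresentations $U$
over $\mathbb F_r$ with $\zeta(U)>0$. It is empty if and only if $M$ is stable,
since semistability does not change under field extension. If it is nonempty,
let $U_0$ maximize $\zeta$. Then
\[ \zeta(U+U_0)=\zeta(U)+\zeta(U_0)-\zeta(U\cap U_0)\ge\zeta(U). \]
The order preserving maps $U\subset U+U_0\supset U_0$ thus contract the poset to
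a point. Taking Euler characteristics, we find that the sum of $(-1)^k$ over all
chains $U_1\subsetneq\dots\subsetneq U_k$ in the poset, with $k\ge0$, is $1$ if
$M$ is stable and $0$ otherwise.

We sum this over $M$ and interchange the sums. By the Bruhat decomposition, each
$B_\prec$-orbit of chains of graded subspaces contains exactly one chain of
coordinate subspaces. Such a chain is an ordered partition of $\II$ into $k+1$
blocks. Consider the pairs $i\prec j$ with $i$ in a later block than $j$. If
$k_-$ of them have $m_{ij}=-1$, the orbit has $r^{k_-}$ elements. If $k_+$ of
them have $m_{ij}=1$, each chain in the orbit is preserved by a proportion
$r^{-k_+}$ of $R_\prec(\mathbb F_r)$.

List each block in increasing order and concatenate the lists. This gives a
listing $w$ with $\operatorname{inv}w=k_+-k_-$. The partitions that lead to a
given $w$ correspond to the sets $J$ of cutting positions with
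\[ \{\text{descents of }w\}\subset J\subset\{k:\zeta(W_k)>0\}. \]
The sum of $(-1)^{|J|}$ vanishes unless $w$ is compatible, in which case it is
$(-1)^{\operatorname{des}w}$. So $R_\prec(\mathbb F_r)$ has
$r^{\dim R_\prec}A_\prec(r)$ stable points. By Lang's theorem we obtain
$\#X_\prec(\mathbb F_r)$ on dividing by the order
$(r-1)^{N-1}r^{\dim B_\prec-N}$ of the connected group
$B_\prec/\text{scalars}$. Finally $\dim R_\prec-\dim B_\prec+N=m_\prec$.
\end{proof}

\begin{theorem}\label{thm:formula}
For $0<\theta<1/n$ and every generic $\zeta$ satisfying \eqref{eq:zeta},
\begin{equation}\label{eq:formula}
 c_{\lambda\mu}^\nu(\theta)=
 \frac{C_\lambda C_\mu C_{\nu^*}}{\langle P_\nu,P_\nu\rangle_n}
 \Bigl(\frac{\sin\pi\theta}{\pi}\Bigr)^{N-1}
 \sum_{X_\prec\ne\emptyset}p_\prec(e^{\pi\ii\theta})\,I_\prec.
\end{equation}
\end{theorem}
\begin{proof}
The rational function in Lemma \ref{lem:count} takes integer values at
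infinitely many integers, so it is a polynomial $\Pi(r)$. It is zero if and only
if $X_\prec$ is empty. Since $X_\prec$ is smooth and projective, the Weil
conjectures \cite{Del} show that its odd cohomology vanishes and that
$\Pi(r)=\sum_j\dim H^{2j}(X_\prec)r^j$. Thus
\[ q^{-m_\prec}A_\prec(q^{-2})=(q^{-1}-q)^{N-1}q^{D_\prec}\Pi(q^{-2})
 =(-2\ii\sin\pi\theta)^{N-1}p_\prec(q). \]
Now use Lemma \ref{lem:torus} and \eqref{eq:cV}.
\end{proof}

\begin{remark}
The model for \eqref{eq:formula} is the case of a single arrow between two nodes
of dimension one. It says that the coefficient of $z^k$ in $(1-z)^{-\theta}$ is
$\frac{\sin\pi\theta}{\pi}\int_0^\infty e^{-kx}(e^x-1)^{-\theta}dx$ for $k\ge0$.
\end{remark}

It remains to find the sign of $p_\prec(q)$. We write
$[h]=q^{h-1}+q^{h-3}+\dots+q^{1-h}=\sin(h\pi\theta)/\sin(\pi\theta)$.

\begin{lemma}\label{lem:sign}
If $X_\prec\ne\emptyset$, then $p_\prec(q)$ is a nonempty sum of products of
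factors $[h]$ with $1\le h\le h_n$. In particular it is positive for
$0<\theta<1/h_n$.
\end{lemma}
\begin{proof}
Let $f:Y\to Y'$ be a projective morphism of varieties over a finite field, with
fibers of dimension at most $k$, and let $\mathcal K$ be a pure perverse sheaf on
$Y$. The decomposition theorem and the relative hard Lefschetz theorem
\cite[4.2.4, 5.4.5, 5.4.10]{BBD} give pure perverse sheaves $\mathcal K_j$ on
$Y'$ such that, over $\overline{\mathbb F}_p$,
\[ Rf_*\mathcal K\simeq\bigoplus_{j=0}^k
 \bigl(\mathcal K_j[j]\oplus\mathcal K_j[j-2]\oplus\dots\oplus
 \mathcal K_j[-j]\bigr), \]
where the brackets denote shifts. For
$\chi(\mathcal K)=\sum_j\dim H^j(Y,\mathcal K)q^{-j}$ this means
\begin{equation}\label{eq:HL}
 \chi(\mathcal K)=\sum_{j=0}^k[j+1]\,\chi(\mathcal K_j).
\end{equation}
The constant sheaf on $X_\prec$, shifted by $D_\prec$, is a pure perverse sheaf
on $\Rep^{st}/B_\prec$ with $\chi=p_\prec$. By forgetting one subspace at a
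time, we factor $\Rep^{st}/B_\prec\to\mathcal M$ into projective bundles with
fibers of dimension at most $n-1$. We apply \eqref{eq:HL} to each of them, and
finally to the map from $\mathcal M$ to a point, for which $k=g$. On a point
$\chi$ is a nonnegative integer. The resulting sum is nonempty because
$H^0(X_\prec)\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Jack}}

By the theorems of Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, in the
quiver form of Derksen and Weyman \cite{DW},
\begin{equation}\label{eq:Horn}
 c_{\lambda\mu}^\nu(1)>0\iff\nu\in H(\lambda,\mu)
 \iff\sigma\le0\text{ on }\mathcal E.
\end{equation}
The last two conditions define rational polyhedral cones, so they are equivalent
for real spectra as well.

Suppose $c_{\lambda\mu}^\nu(1)=0$. Then $\sigma(e)>0$ for some
$e\in\mathcal E$. For all small $\theta$ we have $\tau(e)>0$, and we can choose
$\zeta$ with $\zeta(e)>0$. There are no stable representations, and the sum in
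\eqref{eq:formula} is empty. The rational function $c_{\lambda\mu}^\nu(\theta)$
vanishes on an interval, hence identically.

Suppose $c_{\lambda\mu}^\nu(1)>0$ and $0<\theta<1/h_n$. We use a dimension count
as in Schofield \cite{Sch}. Let $\emptyset\ne S\ne\II$ have dimension vector
$e\in\mathcal E$. The pairs of a representation and a subrepresentation of
dimension $e$ form a variety of dimension $\dim\Rep-m(S^c,S)$, which maps onto
$\Rep$. Thus $m(S^c,S)\le0$, and Lemma \ref{lem:Kac} gives $m(S,S^c)\ge1$. By
\eqref{eq:tau} and \eqref{eq:Horn}, $\tau(e)<0$. So we can choose $\zeta$ with
$\zeta\le0$ on $\mathcal E$, and stable representations exist. For an order
$\prec$ that lists the nodes by decreasing dimension we have $R_\prec=\Rep$, so
$X_\prec\ne\emptyset$. The sum in \eqref{eq:formula} is then nonempty, and all
its terms are positive by Lemma \ref{lem:sign}. \qed

\section{Computation of the distribution of the sum}

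In this section $0<\theta<1/h_n$.

\subsection{Proof of Theorem \ref{thm:main} (a) and (c)}\label{sec:limit}

We use the limit transition of Okounkov and Olshanski \cite[Section 4]{OO}, as
in \cite{GM}. If $\kappa\in\mathbb Z^n\cap W$ depends on $L$ and
$\kappa/L\to x$ as $L\to\infty$, then
\begin{equation}\label{eq:OO}
 \frac{P_\kappa(e^{\ii s_1/L},\dots,e^{\ii s_n/L})}{P_\kappa(1^n)}
 \longrightarrow\varphi_s(x).
\end{equation}
Their binomial formula gives convergence of the Taylor coefficients in $s$ along
every such sequence, and the left-hand side is locally bounded on $\mathbb C^n$
because $P_\kappa$ has nonnegative coefficients. Hence \eqref{eq:OO} is uniform
for bounded $\kappa/L$.

Take $\lambda=\lfloor La\rfloor$ and $\mu=\lfloor Lb\rfloor$, and put
\begin{equation}\label{eq:rhoL}
 \rho_L=\sum_\nu c_{\lambda\mu}^\nu(\theta)
 \frac{P_\nu(1^n)}{P_\lambda(1^n)P_\mu(1^n)}\,\delta_{\nu/L}.
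\end{equation}
By Theorem \ref{thm:Jack}, which extends to negative parts by shifting, this is
a probability measure on $H(\lambda/L,\mu/L)$. These sets are uniformly bounded.
Every weak limit point of $\rho_L$ is a probability measure on $H(a,b)$, and it
satisfies \eqref{eq:product} by \eqref{eq:OO}. Since the transform is injective,
there is only one such measure. This proves (a), and also that
$\rho_L\to\rho_{a,b}$.

The same compactness and uniqueness argument shows that $\rho_{a,b}$ is weakly
continuous in $(a,b)$. Therefore
$\rho=\iint\rho_{a,b}\,d\rho_1(a)\,d\rho_2(b)$ is a well defined probability
measure, and $\widehat\rho=\widehat\rho_1\widehat\rho_2$ by \eqref{eq:product}.
If $\widehat\rho\in L^1(\omega)$, we insert \eqref{eq:inv} for a test function
and use Fubini's theorem. This shows that $\rho$ has the density
\eqref{eq:sumdensity}. \qed

\subsection{Proof of Theorem \ref{thm:main} (b)}

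Let $\Delta_n(a)\Delta_n(b)\ne0$. Let $\Omega$ be the set of $c\in W$ with
$\sum c_k=\sum a_k+\sum b_k$, $\Delta_n(c)\ne0$, and
\begin{equation}\label{eq:walls}
 \sum_{i\in I}a_i+\sum_{j\in J}b_j-\sum_{k\in K}c_k\ne0
 \qquad\text{whenever }0<|I|=|J|=|K|<n.
\end{equation}
For $c\in\Omega$ we now let $\sigma$ be the weight \eqref{eq:sigma} formed from
$a,b,c^*$.

We claim that every $\sigma$-semistable representation $M$ is $\sigma$-stable.
Otherwise there is a proper nonzero $U\subset M$ with $\sigma(U)=0$, and both
$U$ and $M/U$ are semistable. The kernel of an arrow is a subrepresentation
concentrated at a node where $\sigma>0$. So all arrows are injective on $U$ and
on $M/U$. Then $\dim U$ increases by $0$ or $1$ at each step of a leg, and
$0<\dim U_o<n$. Hence $\sigma(U)$ is one of the expressions in \eqref{eq:walls},
a contradiction.

It follows that all generic weights near $\sigma$ have the same stable
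representations as $\sigma$, and hence the same $X_\prec$ and $p_\prec$. We show
that on $\Omega$ the measure $\rho_{a,b}$ has the density
\begin{multline}\label{eq:density}
 k_{a,b}(c)=Z_{n,\theta}\,
 \frac{\Delta_n(c)}{\bigl(\Delta_n(a)\Delta_n(b)\bigr)^{\beta-1}}\\
 \times\sum_{X_\prec\ne\emptyset}p_\prec(e^{\pi\ii\theta})
 \int_{\mathcal C_\prec}e^{\sigma\cdot x}
 \prod_{i\ne j}|x_i-x_j|^{-\theta m_{ij}}\,dx
\end{multline}
with respect to $dc_1\cdots dc_{n-1}$, where
\[ Z_{n,\theta}=\Bigl(\frac{\sin\pi\theta}\pi\Bigr)^{N-1}
 \frac{\Gamma(\theta)^{N-2n}\prod_{j=1}^n\Gamma(j\theta)}
 {n!\,\prod_{j=1}^{n-1}j!^{\,3}}. \]

Let $\lambda,\mu$ be as in \eqref{eq:rhoL}, and let $\nu/L\to c$ with
$|\nu|=|\lambda|+|\mu|$. The weights $\zeta$ in \eqref{eq:formula} satisfy
$\zeta/L\to\sigma$, so for large $L$ the varieties in \eqref{eq:formula} are
those in \eqref{eq:density}. If $X_\prec\ne\emptyset$, every proper nonempty
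initial segment $S$ of $\prec$ spans a subrepresentation of a stable
representation, so $\sigma(S)<0$. Thus $\sigma\cdot x\le-\delta\osc x$ on
$\mathcal C_\prec$ for some $\delta>0$. We replace $x$ by $x/L$ in $I_\prec$ and
use \eqref{eq:dim} together with
\[ e^{-|y|/L}|y|\le L|1-e^{y/L}|\le e^{|y|/L}|y|. \]
By dominated convergence, with a majorant of the form \eqref{eq:bound},
\[ L^{(1-\theta)(N-1)-\theta g}\,I_\prec \]
tends to the integral in \eqref{eq:density}.

The product formulas for $Q_\kappa/P_\kappa$, for
$\langle P_\kappa,P_\kappa\rangle_k$ and for $P_\kappa(1^n)$ in
\cite[VI.10]{Mac} give, when all gaps between the parts tend to infinity,
\begin{gather*}
 \langle P_\kappa,P_\kappa\rangle_n\to n!,\qquad
 \langle P_{\kappa[k]},Q_{\kappa[k]}\rangle_k\sim
 \frac{k!}{\Gamma(\theta)^k}\prod_{j=1}^k(\kappa_j-\kappa_{k+1})^{\theta-1},\\
 P_\kappa(1^n)\sim\Delta_n(\kappa)^\theta
 \prod_{j=1}^n\frac{\Gamma(\theta)}{\Gamma(j\theta)}.
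\end{gather*}
By \eqref{eq:C},
$C_\kappa\sim\Gamma(\theta)^{\binom n2}\Delta_n(\kappa)^{1-\theta}/
\prod_{j<n}j!$. We insert these relations in \eqref{eq:formula} and
\eqref{eq:rhoL}. The total exponent of $L$ is
\[ (3-4\theta)\tbinom n2-(1-\theta)(N-1)+\theta g=1-n, \]
and we obtain $L^{n-1}\rho_L(\{\nu/L\})\to k_{a,b}(c)$. This holds along every
sequence $\nu/L\to c\in\Omega$, hence locally uniformly. Passing to the limit in
Riemann sums proves \eqref{eq:density}.

If $c\in\Omega\cap H(a,b)$, then $\sigma$-semistable representations exist by
\eqref{eq:Horn}, and they are stable. So the sum in \eqref{eq:density} is
nonempty, and $k_{a,b}(c)>0$ by Lemma \ref{lem:sign}. Rotations in coordinate
planes show that $H(a,b)$ contains
$a+b-\varepsilon(\mathbf e_j-\mathbf e_{j+1})$ for all $j<n$ and all small
$\varepsilon\ge0$. Thus this convex polytope has dimension $n-1$, and
$\Omega\cap H(a,b)$ is dense in it. The support of $\rho_{a,b}$ is therefore
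$H(a,b)$. \qed

\section{More on addition for general $\beta$}

For $\theta>1/h_n$ the factors $[h]$ in Lemma \ref{lem:sign} need not be
positive, and our proof of positivity stops. We give two results that hold
without restriction on $\beta$.

\subsection{The Horn inequalities}

For every $\beta>0$ the sum of $a$ and $b$ is defined as the distribution
\begin{equation}\label{eq:distr}
 f\mapsto\gamma^{-2}\int_W\widehat f(s)\varphi_s(a)\varphi_s(b)\,d\omega(s)
\end{equation}
on symmetric functions $f\in C_c^\infty(\mathbb R^n)$. By \eqref{eq:inv} it is
integration against $\rho_{a,b}$ whenever \eqref{eq:product} holds.

\begin{corollary}
For every $\beta>0$ and all $a,b\in W$, the distribution \eqref{eq:distr}
vanishes on every $f$ that vanishes on $H(a,b)$.
\end{corollary}
\begin{proof}
For $\Re\theta>0$ the Dunkl kernel is holomorphic in $\theta$, and
$|E(x,\ii s)|\le\sqrt{n!}$ for real $x$ and $s$, see \cite{Opd,dJ}. The function
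$|s|^{2k}\widehat f(s)$ is the transform of $(-\sum T_j^2)^kf$, which is a
polynomial in $\theta$ with coefficients in $C_c^\infty$. So $\widehat f$
decreases rapidly, locally uniformly in $\theta$, and the integral in
\eqref{eq:distr} is holomorphic for $\Re\theta>0$. It vanishes for
$0<\theta<1/h_n$ by Theorem \ref{thm:main}, hence identically.
\end{proof}

\subsection{Well separated spectra}

When one summand is small compared with the gaps of the other, the measure
$\rho_{a,b}$ can be built from a particle system, in the spirit of the
Goldstein-Kac solution of the telegraph equation.

\begin{theorem}
Let $\beta>0$, and suppose that $a_j-a_{j+1}\ge b_1-b_n$ for $j=1,\dots,n-1$.
Then \eqref{eq:product} holds with a probability measure $\rho_{a,b}$.
\end{theorem}
\begin{proof}
Put $\delta=b_1-b_n$. If $\delta=0$, the point mass at $a+b$ works, so let
$\delta>0$. Fix $s$ and put
\[ u(x,y)=\frac1{n!}\sum_{w\in S_n}E(wx,\ii s)E(wy,\ii s). \]
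Since $E(wx,\ii s)=E(x,\ii w^{-1}s)$, the operator $T_j$ has the same effect on
$u$ in $x$ as in $y$. Also $u(r_{jk}x,y)=u(x,r_{jk}y)$. Apply $\sum v_jT_j$ in
both variables at $y=tv$, where $t>0$ and $\Delta_n(x)\ne0$. By
\eqref{eq:Dunkl},
\begin{equation}\label{eq:generator}
 v\cdot\nabla_xu-v\cdot\nabla_yu+\sum_{j<k}R_{jk}
 \bigl(u(x,r_{jk}y)-u(x,y)\bigr)=0,
\end{equation}
where
\[ R_{jk}=\theta\Bigl(\frac1t-\frac{v_j-v_k}{x_j-x_k}\Bigr). \]
Let $t$ decrease at unit speed from $1$ to $0$. Start with $x=a$ and with $v$ a
uniformly random permutation of $b$. Let $x$ move with velocity $v$, and
interchange $v_j$ and $v_k$ at rate $R_{jk}$. Gaps shrink at speed at most
$\delta$, so $x_j-x_{j+1}\ge t\delta$ throughout. Hence
$0\le R_{jk}\le2\theta/t$, and the process is well defined for $t>0$. Since the
velocities are bounded, $x$ has a limit $c\in W$ as $t\to0$.

By \eqref{eq:generator}, $u(x,tv)$ is a bounded martingale. Its initial mean is
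$\varphi_s(a)\varphi_s(b)$, and its limit is $u(c,0)=\varphi_s(c)$. The process
does not depend on $s$, so the law of $c$ satisfies \eqref{eq:product}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake and J. Shiraishi, Excited states of
the Calogero-Sutherland model and singular vectors of the $W_N$ algebra,
Nuclear Phys. B 449 (1995), 347--374.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers,
Ast\'erisque 100 (1982).

\bibitem{Del} P. Deligne, La conjecture de Weil I, Publ. Math. IH\'ES 43 (1974),
273--307.

\bibitem{DW} H. Derksen and J. Weyman, Semi-invariants of quivers and saturation
for Littlewood-Richardson coefficients, J. Amer. Math. Soc. 13 (2000), 467--479.

\bibitem{GM} V. Gorin and A.W. Marcus, Crystallization of random matrix orbits,
Int. Math. Res. Not. (2020), arXiv:1706.07393.

\bibitem{dJ} M.F.E. de Jeu, The Dunkl transform, Invent. Math. 113 (1993),
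147--162.

\bibitem{Kac} V.G. Kac, Infinite root systems, representations of graphs and
invariant theory, Invent. Math. 56 (1980), 57--92.

\bibitem{King} A.D. King, Moduli of representations of finite dimensional
algebras, Quart. J. Math. 45 (1994), 515--530.

\bibitem{Kly} A.A. Klyachko, Stable bundles, representation theory and Hermitian
operators, Selecta Math. 4 (1998), 419--445.

\bibitem{KT} A. Knutson and T. Tao, The honeycomb model of
$GL_n(\mathbb C)$ tensor products I, J. Amer. Math. Soc. 12 (1999), 1055--1090.

\bibitem{KR} A.B.J. Kuijlaars and P. Rom\'an, Spherical functions approach to
sums of random Hermitian matrices, Int. Math. Res. Not. (2019),
arXiv:1611.08932.

\bibitem{Law} J. Lawrence, Polytope volume computation, Math. Comp. 57 (1991),
259--271.

\bibitem{Lus} G. Lusztig, Quivers, perverse sheaves, and quantized enveloping
algebras, J. Amer. Math. Soc. 4 (1991), 365--421.

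\bibitem{Mac} I.G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed.,
Oxford University Press, 1995.

\bibitem{Mer} P. Mergny, Stability of the Markov-Krein transform under classical
convolutions, arXiv:2610.18436.

\bibitem{Mic} R. Mickler, StanleyConjecture: Lean 4 formalization of Stanley's
conjectures on Jack Littlewood-Richardson coefficients and of the Macdonald
generalization of Ben Dali and D'Adderio, GitHub repository, 2026, as cited in
\cite{Saf}.

\bibitem{OO} A. Okounkov and G. Olshanski, Shifted Jack polynomials, binomial
formula, and applications, Math. Res. Lett. 4 (1997), 69--78.

\bibitem{Opd} E.M. Opdam, Dunkl operators, Bessel functions and the discriminant
of a finite Coxeter group, Compositio Math. 85 (1993), 333--373.

\bibitem{Rei} M. Reineke, The Harder-Narasimhan system in quantum groups and
cohomology of quiver moduli, Invent. Math. 152 (2003), 349--368.

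\bibitem{Ros} M. R\"osler, A positive radial product formula for the Dunkl
kernel, Trans. Amer. Math. Soc. 355 (2003), 2413--2438.

\bibitem{RV98} M. R\"osler and M. Voit, Markov processes related with Dunkl
operators, Adv. in Appl. Math. 21 (1998), 575--643.

\bibitem{RV26} M. R\"osler and M. Voit, Dunkl theory, convolution algebras, and
related Markov processes, arXiv:2609.26394.

\bibitem{Saf} N. Safonkin, Remarks on Stanley's conjecture for Macdonald
polynomials, arXiv:2612.37640.

\bibitem{Sch} A. Schofield, General representations of quivers, Proc. London
Math. Soc. 65 (1992), 46--64.

\bibitem{Sta} R.P. Stanley, Some combinatorial properties of Jack symmetric
functions, Adv. Math. 77 (1989), 76--115.

\end{thebibliography}
\end{document}
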